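\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{thm}{Theorem}
\newcommand{\RM}{\mathbb{R}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\TM}{\mathbb{T}}
\newcommand{\QM}{\mathbb{Q}}
\newcommand{\CM}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[1]{\left<#1\right>}

\title{On the Existence and Nonlinear Stability of Multi-Phase Waves and Quasicrystals via Phase Modulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
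\maketitle

\begin{abstract}
In this paper, we develop a nonlinear stability theory for waves with any number of phases in any number of space dimensions, for equations of KdV, wave and gradient type. The waves may be multiply periodic or spatially quasi-periodic, and no integrability is assumed. We show that if the second variation of the energy is positive up to phase modulation, then solutions with small localized initial perturbations stay close to a modulated wave for all time. The same positivity also solves the small divisor problem, so that such waves can be constructed from approximate solutions without excluding parameters. As the main application, we prove that the Lifshitz--Petrich equation has exact twelve-fold symmetric quasicrystals, and that they are nonlinearly stable. We also obtain stable two-phase waves of a scalar equation of KdV type.
\end{abstract}

\section{Introduction}

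This paper concerns waves with several phases in equations of Korteweg--de Vries type,
\begin{equation}\label{eqn:kdv}
u_t=\partial_{x_1}\cF(u),\qquad \cF(u):=Pu+F'(u),\qquad x\in\RM^d,
\end{equation}
where $P$ is a symmetric elliptic operator with constant coefficients and $F$ is a polynomial. The generalized KdV (gKdV) and Kawahara equations have this form in any moving frame. We treat at the same time the gradient flow and the wave equation generated by the same energy,
\begin{equation}\label{eqn:others}
u_t=-\cF(u),\qquad\qquad u_{tt}=-\cF(u).
\end{equation}
An \emph{$N$-phase wave} is a solution of $\cF(\bar u)=0$ of the form $\bar u(x)=U(Kx)$, where $U$ is a function on the torus $\TM^N$ and $K$ is an $N\times d$ matrix. When $N=d$ the wave is multiply periodic. When $N>d$ it is quasi-periodic. Such waves are the subject of multi-phase Whitham theory \cite{AB,FFM}, and in two and three dimensions they are the continuum models of quasicrystals.

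Johnson, Zumbrun and Bronski \cite{JZB} derived the link between the Whitham system and the spectrum of a periodic gKdV wave by Bloch expansion. Their stated purpose was to prepare for multiply periodic waves, for which no convenient Evans function is available. Since then the nonlinear theory of \emph{periodic} waves has advanced considerably. For dissipative systems, diffusive spectral stability implies nonlinear stability in one dimension \cite{Sc,JNRZ} and for doubly periodic waves in the plane \cite{MR,RW}. For Hamiltonian systems on the line, Bukieda and de Rijk \cite{BdR} recently showed that a conserved energy whose second variation is diffusively stable yields stability up to phase modulation, and they applied this to KdV cnoidal waves. All of these results rest on Bloch theory.

For quasi-periodic waves there is neither an Evans function nor a usable Bloch theory, and even existence is a small divisor problem. Quasipatterns of the Swift--Hohenberg equation were constructed by Braaksma, Iooss and Stolovitch \cite{BIS} with a Nash--Moser scheme that excludes a set of parameters; see also \cite{IR1,IR2}. Stability has been studied through amplitude equations \cite{ER} and numerically. The standard model in which quasicrystals are expected to be stable is that of Lifshitz and Petrich \cite{LP}:
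\begin{equation}\label{eqn:lp}
\cF(u)=(\Delta+1)^2(\Delta+q^2)^2u+\eps^2(-\mu u-u^2+u^3),\qquad q=2\cos\frac{\pi}{12},\quad x\in\RM^2 .
\end{equation}
They compared the energies of several candidate patterns in the limit $\eps\to0$, and observed a dodecagonal pattern in simulations. To our knowledge, nonlinear stability under localized perturbations has not been proved for this pattern, or for any spatially quasi-periodic wave of a non-integrable translation invariant equation.

We prove the following. Theorem \ref{thm:stab} states that an $N$-phase wave with Diophantine $K$ is a local minimizer of the energy, and is stable for all time up to modulation of its $N$ phases, provided it satisfies a linear condition (D). For multiply periodic waves, (D) follows from the usual diffusive condition on the Bloch operators. Theorem \ref{thm:kam} states that an approximate wave satisfying a version of (D) lies near an exact wave satisfying (D). Theorem \ref{thm:bif} reduces the hypotheses, in a bifurcation setting, to finite-dimensional conditions. Finally, Theorem \ref{thm:lp} states that for
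\[
-\frac{16}{141}<\mu<\frac{208}{867}
\]
and \emph{every} sufficiently small $\eps$, equation \eqref{eqn:lp} has an analytic, twelve-fold symmetric, four-phase solution $U(Kx)$ such that
\[
\|u(t)-U(Kx+\phi(x,t))\|_{H^4}+\|\nabla\phi(t)\|_{H^4}\le C\,\|u(0)-U(Kx)\|_{H^4}\qquad\text{for all }t\ge0,
\]
for a suitable phase $\phi$, whenever the right side is small. This holds for the gradient flow of \cite{LP} and for the Hamiltonian flow \eqref{eqn:kdv}, and in the corresponding form for the wave equation.

Two ideas are borrowed. The use of an energy that is coercive only up to modulation follows \cite{BdR}. The substitution $v=\phi\cdot\partial_\theta U$ in the linearized equation, followed by $L^2$ estimates, is the device of Kozlov \cite{Ko} and Moser \cite{Mo} for scalar second order problems with one phase function. The main new difficulty is that when $N>d$ a modulation cannot be undone by a change of the space variable. The coefficients of the energy then depend on $\phi$ itself, which is not controlled. We deal with this by localizing in the \emph{values} of $\phi$, which works in the plane because of Wente's inequality. We note that (D) asks for a nonnegative second variation. By Sturm's theorem this fails for the Hamiltonian of the third order gKdV equation, so our examples have dispersion of higher order.

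The paper is organized as follows. Section 2 sets up the problem and introduces (D). Section 3 proves nonlinear stability, and Section 4 constructs stable waves from approximate ones. Section 5 treats the Lifshitz--Petrich equation and two further examples. We close with some open problems.

\section{Preliminaries}

Throughout, $u$ takes values in $\RM^\ell$ and $F:\RM^\ell\to\RM$ is a polynomial. The operator $P=P(\nabla)$ is real and symmetric, has constant coefficients and order $2m$ with $m>d/2$, and satisfies
\begin{equation}\label{eqn:garding}
\ip{Pv,v}\ge c\|v\|_{H^m}^2-C\|v\|^2 .
\end{equation}
Here $\|\cdot\|$ is the $L^2$ norm and $\ip{\cdot,\cdot}$ is the bilinear $L^2$ pairing. Repeated indices $1\le i,j\le d$ and $1\le a,b\le N$ are summed.

We write $\TM^N=(\RM/2\pi\ZM)^N$ and $k_n=K^Tn$, and we always assume that $K$ is Diophantine:
\begin{equation}\label{eqn:dioph}
|k_n|\ge c|n|^{-\tau},\qquad n\in\ZM^N\setminus\{0\}.
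\end{equation}
This is automatic if $N=d$ and $K$ is invertible. By \eqref{eqn:dioph}, the set $\{Kx:x\in\RM^d\}$ is dense in $\TM^N$. We identify a function on $\TM^N$ with its restriction to $\theta=Kx$, so that $\nabla$ corresponds to $D:=K^T\partial_\theta$. The operator $\Delta_K=D\cdot D$ is invertible on functions of mean zero, with a finite loss of derivatives. Hence every smooth field $T=(T_1,\dots,T_d)$ on $\TM^N$, with mean $\bar T$, can be written as
\begin{equation}\label{eqn:hodge}
T_i=\bar T_i+D_ih+D_j\Psi_{ij},\qquad h=\Delta_K^{-1}D_jT_j,\qquad \Psi_{ij}=\Delta_K^{-1}(D_jT_i-D_iT_j)=-\Psi_{ji}.
\end{equation}

Now let $U\in C^\infty(\TM^N)$ satisfy $\cF(U)=P(D)U+F'(U)=0$, and put
\[
\bar u(x)=U(Kx),\qquad Z_a=\partial_{\theta_a}U,\qquad L=P+F''(U).
\]
Then $LZ_a=0$. The relative energy of $u=\bar u+v$, with $v\in H^m(\RM^d)$, is
\[
E(u)=\frac12\ip{Pv,v}+\int_{\RM^d}\big(F(\bar u+v)-F(\bar u)-F'(\bar u)\cdot v\big)\,dx .
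\]
It is conserved by \eqref{eqn:kdv} and decreases under the gradient flow. For the wave equation, $E+\frac12\|u_t\|^2$ is conserved.

As in \cite{JNRZ}, we measure perturbations up to modulation. Put $m'=2m+d$ and
\begin{gather*}
\|(\phi,w)\|_*^2=\|\nabla\phi\|_{H^{m'}}^2+\|w\|_{H^m}^2,\\
\dist(u)=\inf\big\{\|(\phi,w)\|_*:\ u=U(Kx+\phi)+w,\ \ \phi\in C_c^\infty(\RM^d;\RM^N)\big\}.
\end{gather*}
Clearly $\dist(u)\le\|u-\bar u\|_{H^m}$, and $\dist$ is $1$-Lipschitz on $\bar u+H^m$. No bound is imposed on $\phi$ itself.

\begin{definition}
The wave $U$ satisfies \emph{(D)} if the Gram matrix $\ip{Z_a,Z_b}_{L^2(\TM^N)}$ is positive definite and, for some $c>0$ and all $v\in H^m(\RM^d)$,
\begin{equation}\label{eqn:D}
\ip{Lv,v}\ge c\,\inf\big\{\|(\phi,w)\|_*^2:\ v=\phi\cdot Z+w\big\}.
\end{equation}
\end{definition}

Here $\phi\cdot Z=\phi_aZ_a$. By density, the infimum in \eqref{eqn:D} may be taken over $\phi\in C_c^\infty$ or over $\phi\in H^{m'+1}$. For $0<\kappa\le1$, we denote by $\Pi$ the Fourier projection onto $|\xi|\le\kappa$.

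\begin{lemma}\label{lem:gram}
Suppose the Gram matrix is positive definite. If $\kappa$ is small, then $\|\phi\cdot Z\|\ge c\|\phi\|$ whenever $\phi=\Pi\phi$. Consequently $\|\psi\|\le C(\|\psi\cdot Z\|+\|\nabla\psi\|)$ for all $\psi\in H^1$.
\end{lemma}

\begin{proof}
Approximate $Z_a\cdot Z_b$ uniformly by trigonometric polynomials. Since $\Pi e^{ik_n\cdot x}\Pi=0$ when $|k_n|>2\kappa$, the operator $\Pi(Z_a\cdot Z_b)\Pi$ differs from the constant Gram matrix by $o(1)$ on the range of $\Pi$ as $\kappa\to0$. This gives the first claim. The second follows from $\|(1-\Pi)\psi\|\le\kappa^{-1}\|\nabla\psi\|$.
\end{proof}

For multiply periodic waves, (D) can be read off from the Bloch operators $L_\xi=e^{-i\xi\cdot x}Le^{i\xi\cdot x}$ acting on periodic functions.

\begin{lemma}\label{lem:bloch}
Let $N=d$. If the $Z_a$ form a basis of $\ker L_0$, and $L_\xi\ge c|\xi|^2$ on the Brillouin zone, then \emph{(D)} holds.
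\end{lemma}

\begin{proof}
Let $v_\xi$ be the Bloch transform of $v$, and let $Q_\xi$ be the quadratic form of $L_\xi$ at $v_\xi$. For $|\xi|\le\kappa$ with $\kappa$ small, let $R_\xi$ be the spectral projection onto the $d$ lowest eigenvalues of $L_\xi$. Define $\hat\phi(\xi)\cdot Z=R_0v_\xi$ for $|\xi|\le\kappa$, and $\hat\phi(\xi)=0$ otherwise. Then $|\xi|^2|\hat\phi|^2\le C|\xi|^2\|v_\xi\|^2\le CQ_\xi$. For $|\xi|\le \kappa$, the remainder $w_\xi=(1-R_\xi)v_\xi+(R_\xi-R_0)v_\xi$ satisfies
\[
\|w_\xi\|_{H^m}^2\le CQ_\xi+C|\xi|^2\|v_\xi\|^2\le CQ_\xi,
\]
by the spectral gap and \eqref{eqn:garding}. For $|\xi|>\kappa$ the same bound holds for $w_\xi=v_\xi$. Now integrate in $\xi$.
\end{proof}

\section{Phase Modulation and Nonlinear Stability}

In this section we show that (D) makes the energy comparable to $\dist(u)^2$. The first step is to expand $E$ about a modulated wave in such a way that only $\nabla\phi$, and not $\phi$, has to be small.

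\begin{lemma}\label{lem:expand}
There is a quadratic form $\mathfrak q(\theta)[G,w]$ in the derivatives of $G$ of order less than $2m$ and of $w$ of order at most $m$, with coefficients in $C^\infty(\TM^N)$, such that the following holds. If $\phi\in C_c^\infty$, $w\in H^m$ and $\|(\phi,w)\|_*\le1$, then
\begin{equation}\label{eqn:expand}
E\big(U(Kx+\phi)+w\big)=\frac12\int\mathfrak q(Kx+\phi)[\nabla\phi,w]\,dx+O\big(\|(\phi,w)\|_*^3\big).
\end{equation}
Moreover, for all $\phi\in C_c^\infty$ and $w\in H^m$,
\begin{equation}\label{eqn:hess}
\int\mathfrak q(Kx)[\nabla\phi,w]\,dx=\ip{Lv,v},\qquad v=\phi\cdot Z+w .
\end{equation}
\end{lemma}

\begin{proof}
Write $\theta=Kx+\phi(x)$, $G_{ai}=\partial_i\phi_a$ and $u_\phi=U(\theta)$. Call an expression a \emph{$G$-polynomial} if it is a polynomial in $G$ and its derivatives of order less than $2m$, with coefficients that are smooth functions of $\theta\in\TM^N$. For such coefficients,
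\begin{equation}\label{eqn:chain}
\partial_i[g(\theta)]=(D_ig)(\theta)+(\partial_{\theta_a}g)(\theta)\,G_{ai}.
\end{equation}
We have
\[
E(u_\phi+w)=E(u_\phi)+\ip{\cF(u_\phi),w}+\tfrac12\ip{(P+F''(u_\phi))w,w}+O(\|w\|_{H^m}^3).
\]
Since $\cF(U)=0$, the residual $\cF(u_\phi)$ is a $G$-polynomial without constant term. The terms containing $w$ therefore have the required form. It remains to show that $E(u_\phi)$ is the integral of a $G$-polynomial with no terms of degree zero or one.

With $e(u)=\frac12u\cdot Pu+F(u)$, we have $E(u_\phi)=\int(e(u_\phi)-e(\bar u))\,dx$, and $e(u_\phi)$ is a $G$-polynomial. Let $e_0(\theta)$ be its constant term. By \eqref{eqn:dioph} we may write $e_0=\bar e_0+D_iY_i$ with $Y$ smooth. As $Y(\theta)-Y(Kx)$ has compact support, \eqref{eqn:chain} gives
\[
\int\big(e_0(\theta)-e_0(Kx)\big)\,dx=-\int(\partial_{\theta_a}Y_i)(\theta)\,G_{ai}\,dx .
\]
In the linear terms we remove all derivatives from $G$ by integrating by parts and using \eqref{eqn:chain}. Thus, up to terms of degree at least two,
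\[
E(u_\phi)=\int T_{ai}(\theta)\,G_{ai}\,dx
\]
for some smooth $T$. Since $\bar u$ is a critical point, the first variation at $\phi=0$ vanishes. Hence $D_iT_{ai}=0$ on $\{Kx\}$, and so on all of $\TM^N$. By \eqref{eqn:hodge}, $T_{ai}=\bar T_{ai}+D_j\Psi_{aij}$ with $\Psi$ antisymmetric in $i,j$. The constant part integrates to zero. Using \eqref{eqn:chain} and $\partial_jG_{ai}=\partial_iG_{aj}$, the other part is
\[
\int(D_j\Psi_{aij})(\theta)\,G_{ai}\,dx=-\int(\partial_{\theta_b}\Psi_{aij})(\theta)\,G_{bj}G_{ai}\,dx,
\]
which is quadratic. The terms of degree at least three are $O(\|(\phi,w)\|_*^3)$ by Sobolev embedding. This proves \eqref{eqn:expand}. Finally, replace $(\phi,w)$ by $(t\phi,tw)$ and compare the coefficients of $t^2$ to get \eqref{eqn:hess}.
\end{proof}

The form in \eqref{eqn:expand} is evaluated at $Kx+\phi$, whereas (D) concerns a constant phase shift. We shall cut $\RM^d$ into regions on which $\phi$ is nearly constant modulo $2\pi$. The next lemma shows that this almost preserves the gradient structure, on which the positivity depends.

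\begin{lemma}\label{lem:wente}
Let $\chi\in C^\infty(\TM^N)$ and $\phi\in C_c^\infty$, with $\|\nabla\phi\|_{H^{m'}}\le\eta\le1$. Then there is $\tilde\phi\in C_c^\infty$ such that $\|\chi(\phi)\nabla\phi-\nabla\tilde\phi\|_{H^{m'}}\le C_\chi\eta^2$.
\end{lemma}

\begin{proof}
Gradients of test functions are dense among the curl-free fields in $H^{m'}$. It thus suffices to bound
\[
\omega=\operatorname{curl}\big(\chi(\phi)\nabla\phi_a\big)=\nabla[\chi(\phi)]\wedge\nabla\phi_a
\]
by $C_\chi\eta^2$ in $H^{m'-1}\cap\dot H^{-1}$. The bound in $H^{m'-1}\cap L^1$ is immediate. If $d=1$ then $\omega=0$, and if $d\ge3$ then $L^1\cap L^2\subset\dot H^{-1}$. If $d=2$ we use Wente's inequality \cite{We,CLMS}, which states that
\[
\|\nabla f\wedge\nabla g\|_{\dot H^{-1}(\RM^2)}\le C\|\nabla f\|\,\|\nabla g\|\qquad\text{for } f,g\in C_c^\infty(\RM^2).
\]
It applies with $f=\chi(\phi)-\chi(0)$ and $g=\phi_a$.
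\end{proof}

\begin{thm}\label{thm:stab}
Let $U$ be an $N$-phase wave satisfying \emph{(D)}. There are $\delta_0,c,C>0$ such that
\begin{equation}\label{eqn:coer}
c\,\dist(u)^2\le E(u)\le C\,\dist(u)^2\qquad\text{whenever }\dist(u)\le\delta_0 .
\end{equation}
Consequently, let $\delta$ be small, and let $u:[0,T)\to\bar u+H^m$ be continuous with $\dist(u(0))\le\delta$ and $E(u(t))\le\delta^2$ for all $t$. Then $\dist(u(t))\le C\delta$ for all $t$, with $C$ independent of $T$.
\end{thm}

\begin{proof}
Lemma \ref{lem:expand} gives $|E(u)|\le C\dist(u)^2$. For the lower bound we may assume $\dist(u)>0$. Choose $u=U(Kx+\phi)+w$ with $\eta:=\|(\phi,w)\|_*\le2\dist(u)$, and put $\theta=Kx+\phi$.

\emph{Localization.} Fix a small $\lambda>0$. Take a finite smooth partition $\sum_l\chi_l^2=1$ on $\TM^N$, with $\chi_l$ supported within distance $\lambda$ of a point $\theta_l\in\{Ky:y\in\RM^d\}$. From now on $\chi_l$ stands for $\chi_l(\phi(x))$. Constants in $O_\lambda$ may depend on $\lambda$, while all others do not, and $\eta$ is taken small depending on $\lambda$.

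We have $\|\nabla\chi_l\|_{H^{m'}}=O_\lambda(\eta)$. Hence multiplication by $\chi_l$ commutes with derivatives up to relative errors $O_\lambda(\eta)$. In particular, for integers $0\le s\le m'+1$,
\begin{equation}\label{eqn:ims}
\sum_l\|\chi_lf\|_{H^s}^2\le2\|f\|_{H^s}^2,\qquad\Big\|\sum_l\chi_lf_l\Big\|_{H^s}^2\le2\sum_l\|f_l\|_{H^s}^2 .
\end{equation}
Put $w_l=\chi_lw$. By Lemma \ref{lem:wente}, choose $\phi_l\in C_c^\infty$ with $\nabla\phi_l=\chi_l\nabla\phi+O_\lambda(\eta^2)$ in $H^{m'}$. Then $\eta_l:=\|(\phi_l,w_l)\|_*$ satisfies $\sum\eta_l^2\le3\eta^2$. On the support of $\chi_l$, the point $\theta$ is within $\lambda$ of $Kx+\theta_l$. Therefore \eqref{eqn:expand} gives
\begin{equation}\label{eqn:sum}
E(u)=\frac12\sum_lQ_l+O(\lambda\eta^2)+O_\lambda(\eta^3),\qquad Q_l:=\int\mathfrak q(Kx+\theta_l)[\nabla\phi_l,w_l]\,dx .
\end{equation}

\emph{Local improvement of the phase.} Each $U(Kx+\theta_l)$ is a spatial translate of $\bar u$. So \eqref{eqn:hess}, \eqref{eqn:D} and Lemma \ref{lem:gram} apply to it with the same constants. Put $Z^l=Z(Kx+\theta_l)$. Then $Q_l\ge0$, and there is $\psi_l\in C_c^\infty$ such that
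\[
\|(\phi_l+\psi_l,\;w_l-\psi_l\cdot Z^l)\|_*^2\le\min\{\eta_l^2,\ CQ_l+\eta^4\}.
\]
The first bound gives $\|\psi_l\cdot Z^l\|+\|\nabla\psi_l\|_{H^{m'}}\le4\eta_l$. By Lemma \ref{lem:gram}, $\|\psi_l\|_{H^{m'+1}}\le C\eta_l$.

\emph{Gluing.} Let $\psi=\sum\chi_l\psi_l$, so that $\|\psi\|_{H^{m'+1}}\le C\eta$, and write $u=U(Kx+\phi+\psi)+w'$. In $H^{m'}$ and $H^m$ respectively,
\begin{align*}
\nabla(\phi+\psi)&=\sum_l\chi_l\nabla(\phi_l+\psi_l)+O_\lambda(\eta^2),\\
w'&=w-\psi\cdot Z(\theta)+O(\eta^2)=\sum_l\chi_l\,(w_l-\psi_l\cdot Z^l)+O(\lambda\eta)+O_\lambda(\eta^2).
\end{align*}
Here we used that $Z(\theta)-Z^l$ and its derivatives of order at most $m$ are $O(\lambda+\eta)$ on the support of $\chi_l$. By \eqref{eqn:ims},
\[
\frac\eta2\le\dist(u)\le\|(\phi+\psi,w')\|_*\le C\Big(\sum_lQ_l\Big)^{1/2}+C\lambda\eta+O_\lambda(\eta^2).
\]
If $\lambda$ and then $\eta$ are small, it follows that $\sum Q_l\ge c_1\eta^2$, with $c_1$ independent of $\lambda$. Inserting this in \eqref{eqn:sum}, and decreasing first $\lambda$ and then $\delta_0$, we obtain \eqref{eqn:coer}.

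For the last statement, note that $\dist(u(t))$ is continuous in $t$. By \eqref{eqn:coer} it cannot take values in $(\delta/\sqrt c,\delta_0]$.
\end{proof}

\begin{corollary}\label{cor:flow}
Let $m>d/2+1$, and let $U$ satisfy \emph{(D)}. Suppose that $u(0)-\bar u\in H^{2m+1}$ and $\|u(0)-\bar u\|_{H^m}\le\delta$ with $\delta$ small. For the wave equation suppose also that $\|u_t(0)\|\le\delta$. Then the solutions of \eqref{eqn:kdv} and \eqref{eqn:others} exist for all $t\ge0$, and there are phases $\phi(t)$ with
\begin{equation}\label{eqn:stab}
\|u(t)-U(Kx+\phi(t))\|_{H^m}+\|\nabla\phi(t)\|_{H^{m'}}\le C\delta\qquad\text{for all }t\ge0 .
\end{equation}
\end{corollary}

\begin{proof}
The equations \eqref{eqn:others} are semilinear. In \eqref{eqn:kdv}, $\partial_{x_1}P$ is skew-adjoint and $F''$ is symmetric. So the standard energy method gives local solutions, which can be continued as long as $\|u\|_{W^{1,\infty}}$ stays bounded. They satisfy $E(u(t))\le C\delta^2$. Theorem \ref{thm:stab} gives \eqref{eqn:stab}, which in turn bounds $\|u\|_{W^{1,\infty}}$.
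\end{proof}

\begin{remark}
By \eqref{eqn:stab}, on every unit ball and at every time the solution is $O(\delta)$-close to an exact phase shift of the wave, so no defect ever forms. If $d\ge3$, Sobolev's inequality gives $\|\phi(t)\|_{L^\infty}\le C\delta$. Then $\|u(t)-\bar u\|_{L^\infty}\le C\delta$ without any modulation.
\end{remark}

\section{Construction of Stable Multi-Phase Waves}

We now show that positivity also yields existence. This requires a form of (D) that makes sense for approximate solutions. In this section, for a smooth and possibly complex function $V$ on $\TM^N$, we write
\[
Z_a=\partial_{\theta_a}V,\qquad L=P+F''(V),\qquad f=\cF(V).
\]
Then $LZ_a=\partial_{\theta_a}f$, and $f\cdot Z_a$ has mean zero.

We consider pairs $X=(\phi,w)$ with $\phi=\Pi\phi$, either on $\RM^d$ or on $\TM^N$. On the torus, $\Pi$ retains the modes with $|k_n|\le\kappa$. In both settings we put
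\[
\|X\|^2=\|D\phi\|^2+\sum_{|\alpha|\le m}\|D^\alpha w\|^2,
\]
with $D=\nabla$ on $\RM^d$. Since $\kappa\le1$, we have $\|D^\alpha\phi\|\le\|D\phi\|$ for all $\alpha\ne0$. We fix a large integer $\sigma$ depending only on $d,N,m,\tau$.

\begin{lemma}\label{lem:form}
In either setting,
\begin{equation}\label{eqn:split}
\ip{L(\phi\cdot Z+w),\,\phi'\cdot Z+w'}=b_V(X,X')+r_V(X,X'),
\end{equation}
where
\begin{align*}
b_V&=\ip{Lw,w'}+\ip{[P,\phi_a]Z_a,w'}+\ip{w,[P,\phi'_a]Z_a}+\sum_{\alpha,\beta\ne0}\int c^{\alpha\beta}_{ab}\,D^\alpha\phi_a\,D^\beta\phi'_b,\\
r_V&=\ip{\phi_a\partial_{\theta_a}f,\,\phi'\cdot Z+w'}+\ip{w,\,\phi_a'\partial_{\theta_a}f}+\int(D_ih_{ab})(D_i\phi_a)\phi_b' ,
\end{align*}
and $h_{ab}=\Delta_K^{-1}(Z_b\cdot PZ_a-Z_a\cdot PZ_b)$. The finitely many coefficients $c^{\alpha\beta}_{ab}$ are independent of $F$ and $\kappa$, and are bounded quadratic maps of $V\in C^\sigma$ into $C^0$. For $V$ in a bounded subset of $C^\sigma$,
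\begin{equation}\label{eqn:rem}
|r_V(X,X')|\le C\|f\|_{C^\sigma}(\|\phi\|+\|w\|)(\|\phi'\|+\|w'\|).
\end{equation}
\end{lemma}

\begin{proof}
We have $L(\phi\cdot Z)=\phi_a\partial_{\theta_a}f+[P,\phi_a]Z_a$. So the only term that needs work is
\[
\ip{[P,\phi_a]Z_a,\phi_b'Z_b}=\sum_{\alpha\ne0}\frac1{\alpha!}\int\big(Z_b\cdot P^{(\alpha)}(D)Z_a\big)\,(D^\alpha\phi_a)\,\phi_b',
\]
where $P^{(\alpha)}$ is the $\alpha$-th derivative of the polynomial $P$. Integrate by parts until a single derivative remains on $\phi$. We obtain terms in which both $\phi$ and $\phi'$ are differentiated, together with $\int J_{iab}(D_i\phi_a)\phi'_b$. Here $J_{iab}$ equals $Z_b\cdot P^{(e_i)}(D)Z_a$ plus total derivatives.

The mean of $J_{iab}$ is $-\ip{V,P^{(e_i)}(D)\partial_{\theta_a}\partial_{\theta_b}V}$. This vanishes because the operator is skew. Taking $\phi'$ constant on the torus shows that $D_iJ_{iab}=Z_b\cdot PZ_a-Z_a\cdot PZ_b$. Hence \eqref{eqn:hodge} gives $J_{iab}=D_ih_{ab}+D_j\Psi_{ijab}$. By antisymmetry,
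\[
\int(D_j\Psi_{ijab})(D_i\phi_a)\phi_b'=-\int\Psi_{ijab}\,D_i\phi_a\,D_j\phi_b',
\]
and this term goes into $b_V$. Finally, $F''$ is symmetric, so $\Delta_Kh_{ab}=Z_b\cdot\partial_{\theta_a}f-Z_a\cdot\partial_{\theta_b}f$. This gives \eqref{eqn:rem}.
\end{proof}

The form $b_V$ involves $\phi$ and $\phi'$ only through their derivatives. The representation $v=\phi\cdot Z+w$ is redundant, and we remove the redundancy with a penalty:
\[
B_V(X,X')=b_V(X,X')+\ip{\Pi(Z_a\cdot w),\Pi(Z_a\cdot w')}.
\]
For $V,\tilde V$ in a bounded subset of $C^\sigma$, and uniformly in $\kappa$,
\begin{equation}\label{eqn:lip}
|B_V(X,X')-B_{\tilde V}(X,X')|\le C\|V-\tilde V\|_{C^\sigma}\|X\|\,\|X'\| .
\end{equation}

\begin{definition}
A real function $V$ satisfies \emph{(C)} with constants $\kappa,\gamma\in(0,1]$ if $\kappa\neq|k_n|$ for all $n$ and, for all real pairs $X=(\phi,w)$ on $\RM^d$ with $\phi=\Pi\phi\in L^2$ and $w\in H^m$,
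\begin{equation}\label{eqn:C}
\|\phi\cdot Z\|^2\ge\gamma\|\phi\|^2,\qquad B_V(X,X)\ge\gamma\|X\|^2 .
\end{equation}
\end{definition}

\begin{lemma}\label{lem:CD}
\emph{(i)} If $V$ satisfies \emph{(C)}, then \eqref{eqn:C} holds also on $\TM^N$.

\emph{(ii)} An exact wave satisfies \emph{(D)} if and only if it satisfies \emph{(C)} for some $\kappa$ and $\gamma$.
\end{lemma}

\begin{proof}
(i) This is the usual passage between the two realizations of an almost periodic operator \cite{Sh}. Let $X$ be a pair of trigonometric polynomials, and let $\vartheta$ be a real Schwartz function with $\|\vartheta\|=1$ and $\hat\vartheta$ of compact support. Apply \eqref{eqn:C} to $\delta^{d/2}\vartheta(\delta x)X(Kx)$ and let $\delta\to0$. No frequency lies on the sphere $|\xi|=\kappa$, so every term converges to its counterpart on the torus.

(ii) For an exact wave $r_V=0$. Let $\mathcal G=\Pi(Z_a\cdot Z_b)\Pi$. Assume (C). The Gram matrix is positive by (i), applied to constant $\phi$. Given $v$, put $\phi=\mathcal G^{-1}\Pi(Z\cdot v)$ and $w=v-\phi\cdot Z$. Then $\Pi(Z\cdot w)=0$, so $\ip{Lv,v}=B_V(X,X)\ge c\|X\|_*^2$.

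Conversely, assume (D), and take $\kappa$ as in Lemma \ref{lem:gram}, different from all $|k_n|$. Given $X$, let $\phi\cdot Z+w=\phi'\cdot Z+w'$ be any other representation, and put $\psi=\phi-\phi'$. Then $(1-\Pi)\psi=-(1-\Pi)\phi'$, and
\[
\mathcal G\,\Pi\psi=\Pi(Z\cdot w')-\Pi(Z\cdot w)+\Pi\big(Z\cdot(((1-\Pi)\phi')\cdot Z)\big).
\]
Hence $\|\psi\|_{H^m}\le C\|(\phi',w')\|_*+C\|\Pi(Z\cdot w)\|$. The same bound follows for $X=(\phi'+\psi,\,w'-\psi\cdot Z)$. Taking the infimum over $(\phi',w')$ and using \eqref{eqn:D} gives \eqref{eqn:C}.
\end{proof}

For analytic functions we use the norms
\[
|V|_\rho=\sup\big\{\|V(\cdot+z)\|_{C^\sigma(\TM^N)}:\ z\in\CM^N,\ |\operatorname{Im}z|<\rho\big\}.
\]

\begin{thm}\label{thm:kam}
There is an exponent $\nu$, depending only on $d,N,m,\tau$, with the following property. Let $V_*$ be real analytic with $|V_*|_{\rho_*}<\infty$, and let it satisfy \emph{(C)} with constants $\kappa,\gamma$. If $|\cF(V_*)|_{\rho_*}\le c\gamma^\nu$, then there is a real analytic solution of $\cF(U)=0$ that satisfies \emph{(D)}, with
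\[
\|U-V_*\|_{C^\sigma}\le C\gamma^{1-\nu}|\cF(V_*)|_{\rho_*}.
\]
The constants $c,C>0$ depend only on $K$, $P$, $\rho_*$, and bounds for $|V_*|_{\rho_*}$ and for the degree and coefficients of $F$.
\end{thm}

\begin{proof}
We work on the torus. Let $\mathcal H$ be the completion in $\|\cdot\|$ of the space of complex pairs of trigonometric polynomials $X=(\phi,w)$ with $\phi=\Pi\phi$ of mean zero. Put $\rho_0=c_0\gamma$ with $c_0$ small. Suppose that $V$ is real analytic, that $\rho\le\rho_0$, and that
\begin{equation}\label{eqn:near}
|V-V_*|_\rho\le c_0\gamma .
\end{equation}
For $|\operatorname{Im}z|<\rho$, the translate $V_z=V(\cdot+z)$ is then within $Cc_0\gamma$, in $C^\sigma$, of the real translate $V_*(\cdot+\operatorname{Re}z)$. By Lemma \ref{lem:CD}(i) and \eqref{eqn:lip},
\[
\operatorname{Re}B_{V_z}(X,\bar X)\ge\frac\gamma2\|X\|^2 .
\]
Likewise, the operator $\mathcal G$ formed from $V_z$ has an inverse of norm at most $2/\gamma$. Below, $\nu_1$ denotes exponents depending only on $d,N,m,\tau$.

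\emph{The correction.} Since $f\cdot Z_a$ has mean zero, \eqref{eqn:dioph} gives
\[
|\ip{f_z,\phi'\cdot Z_z+w'}|\le C|f|_\rho\|X'\| .
\]
By the Lax--Milgram lemma there is a unique $X_z\in\mathcal H$ with
\begin{equation}\label{eqn:lm}
B_{V_z}(X_z,X')=-\ip{f_z,\phi'\cdot Z_z+w'}\qquad\text{for all }X'\in\mathcal H,
\end{equation}
and $\|X_z\|\le C\gamma^{-1}|f|_\rho$. Equation \eqref{eqn:lm} also holds when $X'=(\text{constant},0)$, as both sides then vanish.

The solution $X_z$ is holomorphic in $z$. By uniqueness, $X_0$ is real and $X_z=X_0(\cdot+z)$ for real $z$. Hence the $n$-th Fourier coefficient of $X_z$ is $e^{in\cdot z}$ times that of $X_0=(\phi,w)$. The coefficients of $D\phi$ and $w$ are therefore bounded by $C\gamma^{-1}|f|_\rho\,e^{-\rho|n|}$. Using \eqref{eqn:dioph} once more, we obtain for $0<\delta<\rho/2$
\begin{equation}\label{eqn:corr}
|\phi|_{\rho-\delta}+|w|_{\rho-\delta}\le C\gamma^{-1}\delta^{-\nu_1}|f|_\rho .
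\end{equation}

\emph{The new error.} Let $v=\phi\cdot Z+w$, $g=Lv+f$ and $y_a=\Pi(Z_a\cdot w)$. Translate all functions by some $z$ with $|\operatorname{Im}z|<\rho-\delta$, and drop $z$ from the notation. By \eqref{eqn:split} and \eqref{eqn:lm},
\[
\ip{g,\phi'\cdot Z+w'}=r_V(X,X')-\ip{y_a,\Pi(Z_a\cdot w')} .
\]
First take $X'=(\psi,-\psi\cdot Z)$ with $\psi=\Pi\psi$. The left side vanishes, so $\ip{y,\mathcal G\psi}=-r_V(X,X')$. By \eqref{eqn:rem},
\[
\|y\|\le C\gamma^{-1}|f|_\rho(\|\phi\|+\|w\|).
\]
Next take $X'=(0,w')$. This gives the same bound for $\|g\|$. Now $\cF(V+v)-g$ is a polynomial in $V$ and $v$ that vanishes to second order in $v$. We pass from $L^2$ to $C^\sigma$ bounds by shrinking the strip again. As long as $|v|_{\rho-\delta}\le1$, this yields
\begin{equation}\label{eqn:quad}
|\cF(V+v)|_{\rho-2\delta}\le C\gamma^{-2}\delta^{-\nu_1}|f|_\rho^2 .
\end{equation}

\emph{Iteration.} Start from $V^0=V_*$, and put $V^{j+1}=V^j+v^j$, $\delta_j=2^{-j-3}\rho_0$ and $\rho_{j+1}=\rho_j-2\delta_j$. Then $\rho_j>\rho_0/2$. Let $f_j=|\cF(V^j)|_{\rho_j}$. By \eqref{eqn:corr} and \eqref{eqn:quad}, there are $C_1$ and $\nu_0$ with
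\[
|v^j|_{\rho_j-\delta_j}\le(C_12^j/\gamma)^{\nu_0}f_j,\qquad f_{j+1}\le(C_12^j/\gamma)^{\nu_0}f_j^2 .
\]
Thus $x_j=(C_12^{j+1}/\gamma)^{\nu_0}f_j$ satisfies $x_{j+1}\le x_j^2$ and bounds $v^j$. Take $\nu=\nu_0+1$ and $c$ small. Then $\sum x_j\le2x_0\le c_0\gamma$, so \eqref{eqn:near} persists and the $V^j$ converge to a solution $U$. By \eqref{eqn:lip}, now on $\RM^d$, the limit satisfies (C) with $\gamma/2$. By Lemma \ref{lem:CD}(ii), it satisfies (D).
\end{proof}

\begin{corollary}\label{cor:persist}
A real analytic wave satisfying \emph{(D)} persists, with the same $K$ and still satisfying \emph{(D)}, when $F$ is replaced by $F+\eps\tilde F$, where $\tilde F$ is any polynomial and $\eps$ is small.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:CD}(ii) the wave satisfies (C). The perturbation changes both $B_U$ and $\cF(U)$ by $O(\eps)$, so Theorem \ref{thm:kam} applies.
\end{proof}

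For example, take two periodic waves as in Lemma \ref{lem:bloch}, of any amplitude, solving two separate equations of the same order. Together they form a $2d$-phase wave of the uncoupled system, and it satisfies (D). If the combined matrix $K$ is Diophantine, this incommensurate pair survives any weak polynomial coupling and remains nonlinearly stable.

\section{Quasicrystals and Two-Phase Waves}

We now verify the hypotheses for scalar equations in dimension $d\le2$ of the form
\begin{equation}\label{eqn:bif}
\cF(u)=Pu+\eps^2F'(u),\qquad P=p(-i\nabla)^2 .
\end{equation}
Here $p(k)$ is a nonconstant real polynomial in $|k|^2$ with $p(0)\ne0$. Its real zero set $\Gamma$ is a finite union of circles if $d=2$, and a finite set if $d=1$. We assume that $S=\Gamma\cap K^T\ZM^N$ is finite, and we write $s=K^Tn_s$ for $s\in S$. Let
\[
V_0=\sum_{s\in S}A_se^{in_s\cdot\theta}
\]
be real, with all $A_s\neq0$, and put $Z^0_a=\partial_{\theta_a}V_0$ and $W=F''(V_0)$. Let $\hat W(k)$ be the Fourier coefficient of $W$ at the wave vector $k$; it vanishes for all but finitely many $k$. Define the matrix
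\[
M=\big(\hat W(k-k')\big)_{k,k'\in\Gamma}.
\]
It does not couple $S$ to $\Gamma\setminus S$, and we call its block on $S$ by $M_S$. Our assumptions are the following.
\begin{enumerate}
\item[(A1)] $F'(V_0)$ has no Fourier modes in $S$.
\item[(A2)] $M\ge0$ on $\ell^2(\Gamma)$, and its kernel is spanned by the coefficient vectors $z^a$ of the $Z_a^0$.
\item[(A3)] For each $\omega\in\RM^d\setminus\{0\}$, the vectors $n_s$ with $\omega\cdot\nabla p(s)\ne0$ span $\RM^N$.
\end{enumerate}

\begin{remark}
To leading order, the part of Whitham's averaged energy that depends on $K$ is $\frac12\sum|A_s|^2p(K^Tn_s)^2$. Its second derivative in a rank one direction $b\otimes\omega$ is
\[
\sum_{s\in S}|A_s|^2\,(\omega\cdot\nabla p(s))^2\,(n_s\cdot b)^2 .
\]
So (A3) is the Legendre--Hadamard condition for the averaged energy at this order. It plays the role that hyperbolicity of the Whitham system plays in \cite{JZB}.
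\end{remark}

\begin{lemma}\label{lem:formal}
Assume \emph{(A1)} and \emph{(A2)}. For each $j\ge0$ there is a real trigonometric polynomial $V=V_0+\eps^2V_1+\dots+\eps^{2j}V_j$ such that $\cF(V)=\eps^{2j+2}R+O(\eps^{2j+4})$, where $R$ has no modes in $S$.
\end{lemma}

\begin{proof}
The case $j=0$ is (A1). Given $V$, add $\eps^{2j+2}(Y-P^{-1}R)$, where $Y$ has modes only in $S$. The new residual is $\eps^{2j+4}(R'+WY)+O(\eps^{2j+6})$, with $R'$ independent of $Y$. The identity $\ip{\cF(V),\partial_{\theta_a}V}=0$, valid for every $V$, shows at leading order that $R'\perp Z_a^0$. By (A2), we can therefore choose a real $Y$ such that $R'+WY$ has no modes in $S$.
\end{proof}

\begin{lemma}\label{lem:model}
Assume \emph{(A2)} and \emph{(A3)}. Let $V$ be real with $V=V_0+O(\eps^2)$ in $C^\sigma$, and let $\kappa\in[\eps/2,\eps]$ differ from all $|k_n|$. For small $\eps$, $V$ satisfies \emph{(C)} with $\gamma=c\eps^2$.
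\end{lemma}

\begin{proof}
By (A3) the $Z_a^0$ are linearly independent. So the first inequality in \eqref{eqn:C} holds as in Lemma \ref{lem:gram}. Since $PZ_a^0=0$, Lemma \ref{lem:form} gives
\[
b_{V_0}(X,X)=\|p(-i\nabla)(\phi\cdot Z^0+w)\|^2+\eps^2\ip{Ww,w}.
\]
We claim that
\begin{equation}\label{eqn:model}
b_{V_0}(X,X)+\eps^2\|\Pi(Z^0w)\|^2\ge c\big(\|\nabla\phi\|^2+\eps^2\|w\|^2\big).
\end{equation}
Grant this for the moment. Replacing $V_0$ by $V$ changes the left side by
\[
O\big(\eps^2\|\nabla\phi\|^2+\eps^2\|\nabla\phi\|\,\|w\|+\eps^4\|w\|^2\big),
\]
which is $O(\eps)$ times the right side. Hence $B_V(X,X)\ge c(\|\nabla\phi\|^2+\eps^2\|w\|^2)$. By \eqref{eqn:garding} we also have $B_V(X,X)\ge c\|w\|_{H^m}^2-C\|w\|^2-C\|\nabla\phi\|^2$. Together these give (C).

To prove \eqref{eqn:model}, let $\Sigma$ be the finite symmetric set of $G\ne0$ with $\hat W(G)\ne0$. If $d=1$ put $\cP=\Gamma$. If $d=2$ let $\cP$ consist of $S$ and all $k\in\Gamma$ with $k+G\in\Gamma$ for some $G\in\Sigma$. In both cases $\cP$ is finite. On $\Gamma\setminus\cP$ the matrix $M$ is the scalar $\hat W(0)$, which is positive by (A2) if this set is nonempty.

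Choose $\lambda>0$ so small that the balls $B(k,\lambda)$, $k\in\cP$, are disjoint, and that for $k\in\cP$ and $G\in\Sigma$ the point $k+G$ is either in $\cP$ or at distance more than $2\lambda$ from $\Gamma$. By (A2) and (A3), the matrix $\operatorname{diag}((\omega\cdot\nabla p(s))^2)+M_S$ is positive definite for each unit vector $\omega$. So we may also assume that
\begin{equation}\label{eqn:pos}
|\xi|^{-2}T(\xi)+M_S\ge c\quad\text{for }0<|\xi|<\lambda,\qquad T(\xi):=\operatorname{diag}\big(p(s+\xi)^2\big)_{s\in S}.
\end{equation}
Next choose $\delta<\lambda$ so small that, if $k$ and $k+G$ both lie in the $\delta$-neighborhood of $\Gamma$ for some $G\in\Sigma$, then $k$ lies in one of the balls. Let $\Omega$ be the union of the balls and this neighborhood. Split $w=w_1+w_2$, with $\hat w_1$ supported in $\Omega$ and $\hat w_2$ in its complement.

By these choices, multiplication by $W$ couples two points of $\Omega$ only if they are of the form $k+\xi$ and $k'+\xi$, with $k,k'\in\cP$ and $|\xi|<\lambda$. So when $w=w_1$, the left side of \eqref{eqn:model} splits into independent pieces. By (A2), the frequencies outside the balls centered on $S$ contribute at least $c\eps^2$ times their squared norm. For the remaining frequencies put
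\[
y=(\hat w(s+\xi))_{s\in S},\qquad z=\hat\phi_a(\xi)z^a\in\ker M_S .
\]
Their contribution is the integral over $|\xi|<\lambda$ of
\[
I(\xi)=|T(\xi)^{1/2}(z+y)|^2+\eps^2\,\bar y\cdot M_Sy+\eps^2\,\mathbf 1_{|\xi|\le\kappa}\sum_a|\overline{z^a}\cdot y|^2 .
\]
If $|\xi|>\kappa$, then $z=0$, and \eqref{eqn:pos} gives $I\ge c\eps^2|y|^2$. If $|\xi|\le\kappa$, the last two terms give $I\ge c\eps^2|y|^2$ by (A2). In this case $T(\xi)=O(\eps^2)$, so $|T^{1/2}z|^2\le CI$. Also $|T^{1/2}z|^2\ge c|\xi|^2|\hat\phi|^2$ by \eqref{eqn:pos}. This proves \eqref{eqn:model} when $w_2=0$.

In general, $|p|\ge c$ outside $\Omega$, with $c$ independent of $\eps$. So $w_2$ adds at least $c\|w_2\|^2-C\eps^2(\|w_1\|\,\|w_2\|+\|w_2\|^2)$, and the negative part is absorbed for small $\eps$.
\end{proof}

\begin{thm}\label{thm:bif}
Assume \emph{(A1)--(A3)}. For every sufficiently small $\eps>0$, equation \eqref{eqn:bif} has a real analytic $N$-phase wave $U=V_0+O(\eps^2)$ that satisfies \emph{(D)}.
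\end{thm}

\begin{proof}
Take $V$ from Lemma \ref{lem:formal} with $j=\lceil\nu\rceil$, so that $|\cF(V)|_1=O(\eps^{2\nu+2})$. By Lemma \ref{lem:model}, $V$ satisfies (C) with $\gamma=c\eps^2$. Theorem \ref{thm:kam} applies, with constants independent of $\eps$.
\end{proof}

We turn to the Lifshitz--Petrich equation \eqref{eqn:lp}, for which
\[
p(k)=(|k|^2-1)(|k|^2-q^2),\qquad q^2=2+\sqrt3,\qquad F'(u)=-\mu u-u^2+u^3 .
\]
Identify $\RM^2$ with $\CM$, and put $\zeta=e^{i\pi/6}$. Take $N=4$ and $k_n=n_1+n_2\zeta+n_3\zeta^2+n_4\zeta^3$. The $k_n$ make up the ring of integers $\ZM[\zeta]$. A nonzero algebraic integer has field norm of modulus at least one, so \eqref{eqn:dioph} holds with $\tau=1$. An element of $\ZM[\zeta]$ of modulus one is a root of unity, by Kronecker's theorem, and $1+\zeta$ is a unit of modulus $q$. Hence
\[
S=S_1\cup S_q,\qquad S_1=\{\zeta^j\},\qquad S_q=\{(1+\zeta)\zeta^j\},\qquad 0\le j<12 .
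\]

\begin{lemma}\label{lem:lp}
Let $A_s=A$ for all $s\in S$, where $\frac4{141}<A<\frac4{51}$, and let $\mu=141A^2-8A$. Then \emph{(A1)--(A3)} hold.
\end{lemma}

\begin{proof}
For (A3), note that $\nabla p(s)$ is a nonzero multiple of $s$, and that $\omega$ is orthogonal to at most one pair $\pm s$. So one of $S_1$ and $S_q$ is kept entirely, and each of them generates $\ZM[\zeta]$.

\emph{The differences $G=s-s'$.} The value of $|G|^2$ depends on the angle between $s$ and $s'$ as follows.
\[
\begin{array}{l|cccccc}
\text{angle}&30^\circ&60^\circ&90^\circ&120^\circ&150^\circ&180^\circ\\ \hline
\text{both in }S_1&2-\sqrt3&1&2&3&q^2&4\\
\text{both in }S_q&1&q^2&2q^2&3q^2&q^4&4q^2\\[6pt]
\text{angle}&15^\circ&45^\circ&75^\circ&105^\circ&135^\circ&165^\circ\\ \hline
\text{one in each}&1&2&q^2&4+\sqrt3&2q^2&5+2\sqrt3
\end{array}
\]
The values $4+\sqrt3$ and $5+2\sqrt3$ are each taken by $24$ vectors $G$; we call these \emph{exceptional}. Every other value is taken by a single rotation orbit of $12$ vectors, lying on symmetry axes of $S$. Let $r(G)$ be the number of pairs with $s-s'=G$. Counting gives $r(0)=24$, and
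\[
r(G)=8\ \text{ if }|G|^2\in\{1,q^2\},\qquad r(G)=6\ \text{ if }|G|^2\in\{2,2q^2\},\qquad r(G)=1\ \text{ if }|G|^2\in\{4,4q^2\},
\]
with $r(G)=2$ for the remaining entries of the table. At each $s\in S$, the coefficient of $V_0^2$ is $8A^2$ and that of $V_0^3$ is $A^3\sum_{s'}r(s-s')=141A^3$. This gives (A1).

Put $t=\frac2{3A}-8$, so that $\frac12<t<\frac{31}2$. From $W=-\mu-2V_0+3V_0^2$ we find
\[
\frac{\hat W(G)}{3A^2}=\begin{cases}4t+9,&G=0,\\ -t,&G\in S,\\ r(G),&\text{otherwise.}\end{cases}
\]

\emph{The block $M_S$.} On vectors proportional to $e^{ij\arg s}$ on each circle, $M_S/3A^2$ acts by the matrix $\left(\begin{smallmatrix}a_j&c_j\\c_j&b_j\end{smallmatrix}\right)$. With $x=j\pi/6$,
\begin{align*}
a_j&=4t+9+(-1)^j+2(2\cos x-t\cos2x+6\cos3x+2\cos4x-t\cos5x),\\
b_j&=4t+9+(-1)^j+2(-t\cos x-t\cos2x+6\cos3x+2\cos4x+2\cos5x),\\
c_j&=2\big(-t\cos\tfrac x2+6\cos\tfrac{3x}2-t\cos\tfrac{5x}2+2\cos\tfrac{7x}2+6\cos\tfrac{9x}2+2\cos\tfrac{11x}2\big).
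\end{align*}
The two eigenvalues are as follows.
\[
\begin{array}{c|c|c|c|c}
j=0&j=\pm1,\pm5&j=\pm2,6&j=\pm3&j=\pm4\\ \hline
62-4t&0&4t-2&6t+12&4t-2\\
4t-2&6t+12&4t-2&6t+12&8t+38
\end{array}
\]
So $M_S\ge0$, with a kernel of dimension four. Differentiating (A1) in $\theta$ shows that the four independent vectors $z^a$ lie in this kernel. Hence they span it.

\emph{The block on $\Gamma\setminus S$.} Its diagonal entries, divided by $3A^2$, equal $4t+9>11$. By Schur's test, it suffices to show that in each row the off-diagonal entries, divided by $3A^2$, have moduli summing to at most $10$. Fix $k\in\Gamma\setminus S$, and call $k'=k+G\in\Gamma$ a neighbor if $G$ is one of the differences in the table.

Given $G$ and the two circles on which $k$ and $k'$ lie, there are at most two possible points $k$. They are mirror images in the line $\RM G$. If $G$ is not exceptional and appears in the row of the table for these two circles, both points belong to $S$. So this case does not occur. Together with the triangle inequality, this leaves two possibilities:
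\begin{enumerate}
\item[(a)] $|k|=|k'|=q$ and $|G|^2\in\{2-\sqrt3,\,2,\,3,\,4,\,4+\sqrt3,\,5+2\sqrt3\}$, with entry at most $6$;
\item[(b)] $|k|\ne|k'|$ and $|G|^2\in\{3,\,4,\,4+\sqrt3,\,5+2\sqrt3\}$, with entry at most $2$.
\end{enumerate}
Suppose first that all neighbors lie on one line through $k$. Then at most one is of type (a) and at most two are of type (b), so the sum is at most $10$.

Otherwise, we have $2k\cdot G=|k'|^2-|k|^2-|G|^2\in\QM(\sqrt3)$ for two independent vectors $G$, whose coordinates lie in $\QM(\sqrt3)$. So the coordinates of $k$ and of all its neighbors lie in $\QM(\sqrt3)$. Apply the automorphism $\sqrt3\mapsto-\sqrt3$ to the coordinates, and denote it by $*$. It preserves the unit circle and takes the circle of radius $q$ to that of radius $1/q$. In case (a) we would have $|G^*|^2\le4/q^2<1.1$, which fails for all six values. In case (b) we have $|G^*|^2\le(1+1/q)^2<2.4$, which excludes $3$ and $4$. Each of the two remaining distances from $k$ is attained by at most two points of the other circle. So the sum is at most $8$. This proves (A2).
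\end{proof}

\begin{thm}\label{thm:lp}
Let $-\frac{16}{141}<\mu<\frac{208}{867}$, and let $A$ be the larger root of $141A^2-8A=\mu$. There is $\eps_0>0$ such that, for every $0<\eps<\eps_0$, the Lifshitz--Petrich equation \eqref{eqn:lp} has a quasi-periodic equilibrium
\[
\bar u(x)=U(Kx)=A\sum_{s\in S}e^{is\cdot x}+O(\eps^2),
\]
with $U$ real analytic on $\TM^4$, which is invariant under rotation by $\pi/6$. It is a local minimizer of the energy in the sense of \eqref{eqn:coer}. It is nonlinearly stable for all time, in the sense of \eqref{eqn:stab} with $m=4$, under each of the flows \eqref{eqn:kdv} and \eqref{eqn:others}.
\end{thm}

\begin{proof}
The stated range of $\mu$ corresponds to $\frac4{141}<A<\frac4{51}$. Apply Lemma \ref{lem:lp}, Theorem \ref{thm:bif}, Theorem \ref{thm:stab} and Corollary \ref{cor:flow}.

For the symmetry, note that multiplication by $\zeta$ induces an automorphism of $\TM^4$ of order twelve, which commutes with $\cF$ and fixes $V_0$. Define the complex strips by a Euclidean norm invariant under it. Then average each correction in Lemma \ref{lem:formal} and Theorem \ref{thm:kam} over the group it generates. The corrections solve equivariant linear equations, exactly or approximately, so all estimates are retained.
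\end{proof}

The range of $\mu$ is the full range in which the amplitude equations on $S$ are stable at $V_0$, since $62-4t$ and $4t-2$ change sign at its endpoints. We end with two simpler applications of Theorem \ref{thm:bif}.

\begin{example}[Two-phase waves of KdV type]
Let $d=1$, and let $q>0$ be any Diophantine number. Consider
\[
u_t=\partial_x\big[(\partial_x^2+1)^2(\partial_x^2+q^2)^2u+\eps^2(270u-320u^3+72u^5)\big],
\]
with $K^T=(1,q)$ and $\Gamma=S=\{\pm1,\pm q\}$. For $V=\sqrt I\cos\theta_1+\sqrt J\cos\theta_2$, the mean of $F(V)$ is
\[
\tfrac{15}4\big[18(I+J)-8(I^2+J^2+4IJ)+I^3+J^3+9IJ(I+J)\big].
\]
This has a critical point at $I=J=1$, with positive Hessian $\frac{15}4\left(\begin{smallmatrix}8&4\\4&8\end{smallmatrix}\right)$. Hence \emph{(A1)} and \emph{(A2)} hold, and \emph{(A3)} is clear. For all small $\eps$ there is an exact two-phase wave $\cos x+\cos qx+O(\eps^2)$, and it is stable in the sense of \eqref{eqn:stab}.
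\end{example}

\begin{example}[Doubly periodic waves]
Let $N=d=2$ and $p=|k|^2-1$, with $F$ as in \eqref{eqn:lp}. Let $S$ be the sixth roots of unity, $A_s=A\in(\frac1{15},\frac23)$ and $\mu=15A^2-2A$. Then \emph{(A1)} and \emph{(A3)} hold. The eigenvalues of $M_S$ are $0$ (twice), $4A-6A^2$ (twice), $6A$ and $30A^2-2A$. On $\Gamma\setminus S$ the matrix $M$ is the scalar $3A^2+2A$. So \emph{(A2)} holds, and Theorem \ref{thm:stab} applies to these hexagonal waves. The corresponding equation \eqref{eqn:kdv} is a fifth order equation of KdV type in the plane.
\end{example}

\section{Conclusions}

We have shown that a single linear condition, positivity of the energy up to phase modulation, gives both the persistence and the nonlinear stability of waves with any number of phases. For multiply periodic waves it follows from the Bloch spectrum, as anticipated in \cite{JZB}. For quasi-periodic waves it takes the place of Bloch theory, and it is also what allows the small divisors to be handled without excluding parameters. In particular, the dodecagonal quasicrystal of Lifshitz and Petrich is an exact and stable solution of their equation.

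Several questions remain. Our stability is in the sense of Lyapunov, with constants that depend on $\eps$. For the gradient flow one expects in addition that perturbations decay diffusively. We have proved local and not global minimality of the quasicrystal. It would also be interesting to justify the multi-phase Whitham equations for modulations of finite strain. In that regime the local wave vectors pass through resonances, and exact waves are available only for Diophantine $K$.

\end{document}
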